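\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,a4}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\newenvironment{proof}{\noindent\textit{Proof:}}{\hfill$\square$\medskip}

\begin{document}
\title{Reconstruction Thresholds and Colourings\\ of Graphs of Large Girth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A reversible Markov chain on a finite graph $H$ defines a branching random walk on the $(k+1)$-regular tree. We prove that if reconstruction is impossible for this walk, then every graph of maximum degree $k+1$ and sufficiently large girth has a homomorphism to $H$. Chains lying exactly on the Kesten--Stigum bound are included. Together with the recently determined threshold for the three-state symmetric channel, our result shows that every graph of maximum degree $5$ and sufficiently large girth is $3$-colourable. The degree $5$ is best possible. It also shows that the random $5$-regular graph has chromatic number $3$ with high probability.
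\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Branching random walks and homomorphisms}

Fix $k\ge2$. Let $T$ be the $(k+1)$-regular tree, and write $B_r(v)$ for the ball of radius $r$ around a vertex $v$. Let $P$ be an irreducible transition matrix on a finite set $\Omega$, reversible with respect to $\pi$. The \textit{branching random walk} on a tree gives one vertex a value with law $\pi$ and then spreads outwards, making an independent $P$-transition along each edge. By reversibility, its law does not depend on the starting vertex.

Let $H$ be the graph on $\Omega$, loops allowed, in which $i$ and $j$ are adjacent when $P_{ij}>0$. The walk is a random homomorphism from the tree to $H$. On $T$ its law is a simple invariant Gibbs measure in the sense of Brightwell and Winkler \cite{BW}.

On the rooted $k$-ary tree, let $\mu_n^i$ be the law of generation $n$ when the root has value $i$. Put
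\[
\tau_n=\max_{i,j}\|\mu_n^i-\mu_n^j\|_{\rm TV}.
\]

\noindent\textit{Definition:} \textit{Reconstruction is impossible} for $P$ and $k$ if $\tau_n\to0$.

\medskip

Let $\theta$ be the largest modulus of an eigenvalue of $P$ on functions of mean zero. Reconstruction is possible whenever $k\theta^2>1$, by the work of Kesten and Stigum \cite{KS}. Martin \cite{Martin} gave conditions under which it is impossible for two-state chains. He applied them to the extremality of the hard-core measure, for which $H$ is an edge with a loop at one end. Later work has located the threshold, exactly or approximately, for several models \cite{BCMR,BST,Sly,OAI3}.

We ask what these thresholds say about finite graphs. A graph of large girth looks locally like a tree, but it has no root from which to run the walk, and it may have no homomorphism to $H$ at all. We show that non-reconstruction removes every such obstruction.

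Two consequences of non-reconstruction are all that we need. Let $P_\delta$ be the matrix with entries $(1-\delta)P_{ij}+\delta\pi_j$. Given a configuration $\sigma$ on the rooted $k$-ary tree, call the root \textit{$r$-free} if, for every $i\in\Omega$, some homomorphism from generations $0,\dots,r$ to $H$ takes the value $i$ at the root and agrees with $\sigma$ on generation $r$. Let $z_r$ be the probability that the root of the $P$-walk is not $r$-free, maximised over the value of the root. The two conditions are:
\begin{itemize}
\item[(A)] reconstruction is impossible for $P_\delta$, for every $\delta\in(0,1)$;
\item[(B)] $z_r\to0$ as $r\to\infty$.
\end{itemize}
Both hold if reconstruction is impossible for $P$. Indeed, the $P_\delta$-walk restarts from $\pi$ on each edge with probability $\delta$. Given the restarts, generation $n$ carries no more information than it does for $P$, which gives (A). The configurations incompatible with the root value $j$ form a $\mu_r^j$-null set, so $z_r\le|\Omega|\tau_r$, which gives (B).

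\begin{theorem}\label{general}
Suppose that reconstruction is impossible for $P$ and $k$, or more generally that {\rm(A)} and {\rm(B)} hold. For every $h\ge1$ and $\eta>0$ there is a $g$ such that each finite graph $G$ of maximum degree at most $k+1$ and girth at least $g$ has the following properties.
\begin{itemize}
\item[(i)] There is a homomorphism from $G$ to $H$. Its values can be prescribed on any set $Z$ of vertices at pairwise distance at least $g$.
\item[(ii)] There is a random homomorphism from $G$ to $H$ whose law on each ball of radius $h$ is within $\eta$, in total variation, of the law of the branching random walk on that ball.
\end{itemize}
\end{theorem}

No randomness or expansion is assumed of $G$, and the critical case $k\theta^2=1$ is allowed. Our main application is critical.

\subsection{Colourings}

If $P$ is simple random walk on a complete graph, homomorphisms to $H$ are proper colourings.

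Gr\"unbaum \cite{Gr} conjectured that there are $\Delta$-regular, $\Delta$-chromatic graphs of arbitrarily large girth. Kostochka showed that, on the contrary, $\Delta/2+2$ colours suffice at large girth (see \cite{JT}). This gives four colours when $\Delta$ is $4$ or $5$. Thornton \cite{Tho} constructed local rules which $3$-colour all but an arbitrarily small fraction of the $4$-regular tree.

For random regular graphs, Shi and Wormald \cite{SW} proved that with high probability the chromatic number is $3$ in degree $4$, is $4$ in degree $6$, and is $3$ or $4$ in degree $5$. The value $3$ in degree $5$ was predicted by the cavity method \cite{KPW}. D\'iaz et al.\ \cite{Diaz} obtained it with probability bounded away from zero, assuming a numerically supported hypothesis about the maximum of a certain function.

\begin{theorem}\label{five}
There is a $g$ such that every finite graph of maximum degree at most $5$ and girth at least $g$ is $3$-colourable. The uniformly random $5$-regular graph on $n$ vertices has chromatic number $3$ with probability tending to $1$ as $n\to\infty$ through even values.
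\end{theorem}

The first statement fails in degree $6$. A random $6$-regular graph is with high probability not $3$-colourable, and it has girth at least $g$ with probability bounded away from zero.

To deduce Theorem \ref{five} from Theorem \ref{general} we use the following result from the recent preprint \cite{OAI3}.
\begin{quote}
For the three-state channel $\lambda\mathbf 1\{i=j\}+(1-\lambda)/3$ on the $k$-ary tree, $k\ge2$, reconstruction is possible if and only if $k\lambda^2>1$.
\end{quote}
We need it only for $k=4$ and $-1/2<\lambda<0$, and only in the proof of Theorem \ref{five}.

For large $\Delta$, Kim \cite{Kim} showed that $(1+o(1))\Delta/\ln\Delta$ colours suffice at girth five. Sly's non-reconstruction bound \cite{Sly} lets us go below $\Delta/\ln\Delta$ at large girth.

\begin{corollary}\label{large}
Fix $0<b<1-\ln2$. For each sufficiently large $\Delta$, every finite graph of maximum degree $\Delta$ and sufficiently large girth has chromatic number at most $\Delta/(\ln\Delta+b)$.
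\end{corollary}

\subsection{Outline of proof}

We simulate the $P_\delta$-walk on $G$ by a local rule and then repair the result. A small density of errors would not be enough, because $G$ may be arbitrarily large and the local lemma needs failure probabilities that beat the volume of a ball. We therefore build a rule whose errors split into two kinds. Those of the first kind behave like independent noise, and those of the second are superexponentially rare in the radius.

Let $\bS=\mathbb R/\mathbb Z$. Label each vertex $v$ by a uniform $\omega_v\in[0,1]$. Label each edge $uv$ by a pair $x_{uv}$, $x_{vu}=x_{uv}+\frac12$ of uniform points of $\bS$. Labels of different vertices and edges are independent. A \textit{local rule of radius $R$} computes the value at $v$ from the isomorphism type of the rooted labelled ball $B_R(v)$.

\begin{proposition}\label{sim}
Let $Q$ be a strictly positive reversible transition matrix for which $k\theta(Q)^2<1$ and reconstruction is impossible. Let $\delta,K>0$. For all large $R$ there is a local rule of radius $R+1$, with output $\sigma'$, having the following property. For every finite subtree $S\subset T$, one can define on the same probability space a $Q$-walk $\sigma$ on $S$ and a set $D\subseteq S$ such that
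\begin{align*}
\PP(X\subseteq D)&\le\delta^{|X|} &&\text{for all }X\subseteq S,\\
\PP(\sigma'_v\ne\sigma_v,\ v\notin D)&\le e^{-KR} &&\text{whenever }B_R(v)\subseteq S.
\end{align*}
\end{proposition}

In Section \ref{smooth} we encode the $Q$-walk by smooth variables on the edges and join their law to product measure by a path of measures. Non-reconstruction gives a logarithmic Sobolev inequality along the whole path.

In Section \ref{transport} we follow this path by the flow of a vector field, as in Moser's method \cite{Moser}. The flow is local up to an error that is exponentially small in every $L^q$ norm, at a rate independent of $q$. This gives Proposition \ref{sim}. The closest earlier construction is that of Nam, Sly and Zhang \cite{NSZ}, who used continuous variables and $L^2$ cancellation to simulate the Ising model beyond uniqueness. The sharp Ising threshold is obtained in \cite{OAII}.

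In Section \ref{repair} we use the local lemma to confine all errors to bounded, well separated trees. Condition (B) lets us recolour around each of them.

\section{A smooth version of the walk}\label{smooth}

In Sections \ref{smooth} and \ref{transport}, the symbols $\pi,\theta,\mu_n^i,\tau_n$ refer to the matrix $Q$ of Proposition \ref{sim}. Constants $C<\infty$ and $\rho<1$ depend only on $k$ and $Q$, and may change from line to line.

\subsection{Exponential decay}

The first lemma is a linearisation argument of the kind used by Janson and Mossel \cite{JM}.

\begin{lemma}\label{decay}
$\tau_n\le C\rho^n$.
\end{lemma}

\begin{proof}
Let $y$ have law $\mu_n=\sum_i\pi_i\mu_n^i$. Put $L_n(i)=\mu_n^i(y)/\mu_n(y)$ and $\chi_n=\EE\|L_n-1\|^2$, with the norm of $L^2(\pi)$. Since $L_n$ is bounded, $\tau_n^2/C\le\chi_n\le C\tau_n$.

Let $u_1,\dots,u_k$ be independent copies of $Q(L_n-1)$. They satisfy
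\[
\EE u_j=0,\qquad \pi(u_j)=0,\qquad \EE\|u_j\|^2\le\theta^2\chi_n,\qquad 1/C\le1+u_j\le C.
\]
The density of $\mu_{n+1}^i$ with respect to $\mu_n^{\otimes k}$ is $w(i)=\prod_j(1+u_j(i))$. Hence $\chi_{n+1}=\EE F(u_1,\dots,u_k)$, where
\[
F=\|w-\pi(w)\|^2/\pi(w).
\]
The function $F$ is smooth on the relevant compact convex set, and it equals $\|u_j\|^2$ when the other arguments vanish.

Write the law of $u_j$ as a point mass at $0$ plus a signed measure, and expand the product of the $k$ laws. By Taylor's formula, each signed factor contributes $O(\chi_n)$. Therefore $\chi_{n+1}\le k\theta^2\chi_n+C\chi_n^2$. As $\chi_n\to0$ and $k\theta^2<1$, the decay is exponential.
\end{proof}

\subsection{Variables on the edges}

\begin{lemma}\label{mid}
There is a smooth map $\alpha$ from $\bS$ to the strictly positive probability vectors on $\Omega$ such that $\int\alpha_i(x)\alpha_j(x+\frac12)\,dx=\pi_iQ_{ij}$.
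\end{lemma}

\begin{proof}
Choose positive probability vectors $e_i$ close to the point masses. The matrices $e_i\otimes e_j$ then form a basis in which the symmetric matrix $M=(\pi_iQ_{ij})$ has positive coefficients.

For $x\in[0,\frac12]$, let the pair $(\alpha(x),\alpha(x+\frac12))$ rest at each $(e_i,e_j)$ in turn, beginning and ending with a rest at $(e_1,e_1)$. Let it move smoothly between rests. If the total moving time is small, then $M/2$ minus the contribution of the moves still has positive coefficients. Take these as the resting times. The total time is $\frac12$, because every matrix integrated has entries summing to $1$. The two halves of the circle contribute $M/2$ and $M^{\sf T}/2$.
\end{proof}

For $t\in[0,1]$, define functions on $\bS^{k+1}$ by
\[
\psi(x_0,\dots,x_k)=\sum_i\pi_i\prod_{j=0}^k\frac{\alpha_i(x_j)}{\pi_i},\qquad \psi_t=1-t+t\psi.
\]
Each $\psi_t$ is a smooth symmetric probability density with uniform one-dimensional marginals, and $1/C\le\psi_t\le C$.

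Consider configurations $x=(x_{uv})$ with $x_{vu}=x_{uv}+\frac12$. There is one coordinate per edge, and both orientations give the same partial derivative. Write $x_{v\cdot}=(x_{vw})_{w\sim v}$. For a finite subtree $S$, let $E(S)$ be the set of edges with at least one end in $S$, and let $\cF_S$ be the $\sigma$-algebra they generate. The densities
\[
\prod_{v\in S}\psi_t(x_{v\cdot})\qquad\text{on }\bS^{E(S)}
\]
are consistent, and define an automorphism-invariant measure $\nu_t$. Until Lemma \ref{local}, expectations are with respect to $\nu_t$. All estimates are uniform in $t$.

The measure $\nu_0$ is the law of the edge labels. At $t=1$, consider the joint density
\begin{equation}\label{joint}
\prod_{v\in S}\Big(\pi_{\sigma_v}\prod_{w\sim v}\frac{\alpha_{\sigma_v}(x_{vw})}{\pi_{\sigma_v}}\Big).
\end{equation}
Its $x$-marginal is $\nu_1$, and by Lemma \ref{mid} its $\sigma$-marginal is the $Q$-walk. Given $x$, the $\sigma_v$ are independent, and the law of $\sigma_v$ is a smooth symmetric function of $x_{v\cdot}$.

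The \textit{children} of a directed edge $a=(u,v)$ are the edges $(v,w)$ with $w\ne u$. Let $W_n(a)$ be generation $n$ of its descendants, with $W_0(a)=\{a\}$, and put $W_{[i,j]}(a)=W_i(a)\cup\dots\cup W_j(a)$. We write $a\preceq b$ if $b$ is in some $W_n(a)$, and $[a,b]$ for the path from $a$ to $b$. The edges \textit{behind} $a$ are the strict descendants of $(v,u)$.

Let $\EE_a$ integrate out the strict descendants of $a$, given all other coordinates. This conditional law depends only on $x_a$. Put $\Ent_af=\EE_a[f\ln f]-\EE_af\ln\EE_af$. A \textit{test function} is a smooth function of finitely many coordinates. For such $f$,
\begin{equation}\label{score}
\partial_a\EE_af=\EE_a[\partial_af+s_af],\qquad s_a=\partial_a\ln\psi_t(x_{v\cdot}).
\end{equation}
Here $|s_a|\le C$ and $\EE_as_a=0$.

Let $p_n(x,y)$ be the density of the values $y$ on $W_n(a)$, given $x_a=x$. The conditional expectation of $s_a$ given $x_a$ and $y$ is
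\[
s_{a,n}=\partial_x\ln p_n(x_a,y).
\]

\subsection{Entropy inequalities}

\begin{lemma}\label{conc}
For $n\ge2$ and bounded measurable $f\ge0$,
\[
(\EE_a[s_{a,n}f])^2\le C\rho^n\,\EE_af\,\Ent_af.
\]
\end{lemma}

\begin{proof}
Write $\osc$ for maximum minus minimum. We first show that
\begin{equation}\label{mix}
\int\osc_xp_n(x,y)\,dy\le C\rho^n.
\end{equation}
Expanding $\psi_t=(1-t)+t\psi$ makes each vertex independently active, with factor $\psi$, or inactive, with factor $1$. It suffices to treat a fixed active set. If the head $v$ of $a$ is inactive, the density does not depend on $x$. Otherwise it equals $\sum_i\alpha_i(x+\frac12)p^i(y)$, where $p^i$ is the density given $\sigma_v=i$. The coordinates of $y$ whose tails lie in the active component of $v$ are generated from the walk in generation $n-1$ below $v$. The remaining coordinates are independent of these and of $i$. Hence $\|p^i-p^j\|_1\le2\tau_{n-1}$, and Lemma \ref{decay} gives (\ref{mix}).

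For $c\in W_j(a)$ with $1\le j<n$, let $y_c$ be the part of $y$ below $c$, and put
\[
o_c=\osc_x\ln p_{n-j}(x,y_c).
\]
Positivity of $\psi_t$ gives $o_c\le C$, and then (\ref{mix}) gives $\EE_co_c\le C\rho^{n-j}$. We have the recursion
\[
p_n(x,y)=\int\psi_t(x+\tfrac12,x_1,\dots,x_k)\prod_{i=1}^kp_{n-1}(x_i,y_i)\,dx_1\cdots dx_k.
\]
The $x$-derivative of the kernel is bounded and has integral zero, so $|s_{a,n}|\le C\sum_{c\in W_1(a)}o_c$.

A Markov kernel with density bounded above and below contracts $\osc\ln$ by a factor $\kappa<1$, by Birkhoff's theorem \cite{Bir}. Thus $o_c\le\kappa\sum_{c'\in W_1(c)}o_{c'}$ when $j<n-1$, and so
\[
|s_{a,n}|\le C\kappa^j\sum_{c\in W_j(a)}o_c\qquad(1\le j<n).
\]
Given generation $j$, the summands are independent. Therefore $\EE_a\exp(\sum_co_c)\le\exp(Ck^j\rho^{n-j})$. This is bounded if $j=\lceil\epsilon n\rceil$ for a small fixed $\epsilon$.

Since $s_{a,n}^2\le C|s_{a,n}|$, we get $\EE_a\exp(s_{a,n}^2/(C\kappa^j))\le C$. The variable $s_{a,n}$ is centred, so $\ln\EE_ae^{\lambda s_{a,n}}\le C\kappa^j\lambda^2$ for all real $\lambda$. Insert this in the entropy inequality
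\[
\lambda\EE_a[s_{a,n}f]\le\Ent_af+\EE_af\,\ln\EE_ae^{\lambda s_{a,n}}
\]
and optimise over $\lambda$.
\end{proof}

The next proof follows the scheme of Martinelli, Sinclair and Weitz \cite{MSW}. Put $I_b(f)=(\partial_bf)^2/f$.

\begin{lemma}\label{lsi}
Every positive test function satisfies $\Ent_af\le C\sum_{b\succ a}\EE_aI_b(f)$.
\end{lemma}

\begin{proof}
For $b\succ a$ put $J_b=\EE_aI_b(\EE_bf)$. Only finitely many of these are nonzero. Let $f_{b,l}$ be $f$ with the descendants of $b$ beyond generation $l$ integrated out.

Given the earlier generations, each generation is a product of measures on $\bS^k$ with densities between $1/C$ and $C$. It therefore satisfies a logarithmic Sobolev inequality with a uniform constant. The chain rule for entropy and the convexity of $I_c$ give, for $b\succeq a$,
\begin{equation}\label{chain}
\EE_a\Ent_bf_{b,l}\le C\sum_{c\in W_{[1,l]}(b)}J_c,
\end{equation}
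with $C$ independent of $l$.

For $l\ge2$, equation (\ref{score}) gives
\[
\partial_b\EE_bf=\EE_b\partial_bf+\EE_b[(s_b-s_{b,l})f]+\EE_b[s_{b,l}f_{b,l}].
\]
The bounded function $s_b-s_{b,l}$ has mean zero given the coordinates outside $W_{[1,l-1]}(b)$. By the $L^1$ Poincar\'e inequality on that torus, the middle term has modulus at most $C_l\sum_{c\in W_{[1,l-1]}(b)}\EE_b|\partial_cf|$. Use Cauchy--Schwarz on the first two terms, and Lemma \ref{conc} with (\ref{chain}) on the third:
\[
J_b\le C_l\sum_{c\in W_{[0,l]}(b)}\EE_aI_c(f)+C\rho^l\sum_{c\in W_{[1,l]}(b)}J_c.
\]
Choose $l$ with $Cl\rho^l\le\frac12$ and sum over $b\succ a$. This gives $\sum_bJ_b\le C\sum_b\EE_aI_b(f)$. Finally, apply (\ref{chain}) with $b=a$ and a depth large enough to contain all descendants on which $f$ depends.
\end{proof}

\section{Transport along the tree}\label{transport}

\subsection{Moving one edge}

If $x_a$ moves, its descendants must also move in order to keep their conditional law. We show that their motion can be made to contract in $\ell^2$, for every configuration.

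We use a theorem of Bakry and Ledoux \cite[Section 4]{BL}. Suppose that a smooth probability density $e^{-U}$ on a flat torus satisfies $\operatorname{Hess}U\ge-C_1$ and a logarithmic Sobolev inequality with constant $C_2$. Then every smooth set of probability $m\le\frac12$ has boundary measure at least $m\sqrt{\ln(1/m)}/C_3$. The constant $C_3$ depends only on $C_1$ and $C_2$, and not on the dimension.

\begin{lemma}\label{block}
There are $\ell\ge2$ and an automorphism-equivariant family of functions $A_{ab}$, $b\in W_{[1,\ell]}(a)$, each a smooth function of $t$ and the coordinates in $W_{[0,\ell]}(a)$, such that
\[
\sum_{b\in W_\ell(a)}A_{ab}^2\le\frac14,\qquad
\partial_a\EE_af=\EE_a\Big[\partial_af+\sum_bA_{ab}\partial_bf\Big].
\]
The identity holds for every test function involving no descendant of $a$ beyond generation $\ell$.
\end{lemma}

\begin{proof}
Fix $t$ and $x=x_a$. The logarithm of the conditional density on $W_{[1,\ell]}(a)$ has Hessian bounded uniformly in $\ell$, since each coordinate occurs in at most two factors. By Lemma \ref{lsi}, the Bakry--Ledoux theorem applies with uniform constants.

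Apply Lemma \ref{conc} to the indicator of a smooth set $X$ or of its complement, whichever has smaller probability. It follows that $|\EE_a[s_{a,\ell}\mathbf 1_X]|$ is at most $C\rho^{\ell/2}$ times the boundary measure of $X$. For large $\ell$, the coarea formula therefore gives
\[
\Big|\int\partial_xp_\ell\,f\,dy\Big|\le\frac14\int p_\ell|\nabla f|\,dy
\]
for all smooth functions $f$ of the values $y$ on $W_\ell(a)$. By the Hahn--Banach theorem, there is a measurable vector field $J(y)$ with $|J|\le p_\ell/4$ and $\partial_xp_\ell+\dv J=0$.

Let $J'$ be a mollification of $J$. For parameters near $(t,x)$, set
\[
J''=J'-\nabla\Delta^{-1}(\partial_xp_\ell+\dv J'),
\]
where $\Delta^{-1}$ inverts the Laplacian on functions of integral zero. This field is smooth and solves the divergence equation exactly. The operator $\nabla\Delta^{-1}$ is bounded on $L^\infty$ of a fixed torus. So $|J''|\le p_\ell/2$ if the mollification is fine enough and the parameters are close enough. A partition of unity in $(t,x)$ gives a smooth solution with this bound for all parameters. Divide it by $p_\ell$ to define $A=(A_{ab})_{b\in W_\ell(a)}$.

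Let $w$ denote the values on $W_{[1,\ell-1]}(a)$, and let $p(x,w,y)$ be the full conditional density. The function $F=\partial_xp+\dv_y(pA)$ has integral zero in $w$. Define the remaining $A_{ab}$ to be the components of $-p^{-1}\nabla_w\Delta_w^{-1}F$. Integration by parts gives the identity. Averaging over the automorphisms of the finite rooted tree gives equivariance, and preserves both the identity and the bound.
\end{proof}

Fix this $\ell$, and put $A_{aa}=1$. For $b\in W_n(a)$, let $m=\lfloor n/\ell\rfloor$ and let $a_j$ be the edge of $[a,b]$ in $W_{j\ell}(a)$. Define
\[
\Gamma_{ab}=A_{a_0a_1}\cdots A_{a_{m-1}a_m}A_{a_mb}.
\]
This depends only on $a$ and its descendants within distance $\ell$ of $[a,b]$. Applying Lemma \ref{block} to $f_{a,\ell}$ and iterating gives, for every test function,
\begin{equation}\label{drag}
\partial_a\EE_af=\EE_a\sum_{b\succeq a}\Gamma_{ab}\partial_bf.
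\end{equation}

We need to sum over all paths through a given edge. Put
\[
\Sigma_n(c)=\sum_{a\preceq c\preceq b,\ b\in W_n(a)}\big(\Gamma_{ab}^2+|\nabla\Gamma_{ab}|^2\big).
\]

\begin{lemma}\label{paths}
For every integer $q\ge1$, $\|\Sigma_n(c)\|_q\le Cq\rho^n$.
\end{lemma}

\begin{proof}
For $b\in W_\ell(a)$ put $w_{ab}=A_{ab}^2+k^{-\ell}/4$. Extend $w$ multiplicatively to $b\in W_{j\ell}(a)$, with $w_{aa}=1$. Then $\sum_{b\in W_{j\ell}(a)}w_{ab}\le2^{-j}$. The one-block weights are bounded below, so the product rule gives
\[
\Gamma_{ab}^2+|\nabla\Gamma_{ab}|^2\le C(m+1)^2w_{aa_m}.
\]
Let $U_j(d)=\sum_{a:\,d\in W_{j\ell}(a)}w_{ad}$. Splitting each path at the last $a_j\preceq c$, we obtain
\begin{equation}\label{split}
\Sigma_n(c)\le C(m+1)^2\sum_{j=0}^m2^{j-m}\sum_{d:\,c\in W_{[0,\ell-1]}(d)}U_j(d).
\end{equation}
Automorphisms act transitively on directed paths of a given length, so $\EE U_j(d)\le2^{-j}$.

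We claim that for any finite connected edge set $Y$ containing $d$,
\begin{equation}\label{cond}
\EE[U_j(d)\mid x_Y]\le C|Y|2^{-j}.
\end{equation}
The terms with $a\in Y$ contribute at most $2|Y|2^{-j}$. For any other term, let $e=a_i$ be the last of $a_0,\dots,a_j$ outside $Y$. There are at most $C|Y|$ choices of $e$, and $e$ determines $i$. The terms with a given $e$ sum to at most $2^{i-j}U_i(e)$. Now $U_i(e)$ depends only on $e$ and the edges behind it, whereas $Y$ consists of strict descendants of $e$. The conditional density of $x_e$ given those descendants is at most $C$. By the Markov property, $\EE[U_i(e)\mid x_Y]\le C2^{-i}$. This proves (\ref{cond}).

Expand $U_j(d)^{q-1}$ as a sum over $q-1$ paths. Each term is determined by a connected edge set containing $d$, of size at most $Cq(j+1)$. Hence
\[
\EE U_j(d)^q\le Cq(j+1)2^{-j}\,\EE U_j(d)^{q-1}.
\]
So $\|U_j(d)\|_q\le Cq(j+1)2^{-j}$, and (\ref{split}) completes the proof.
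\end{proof}

\subsection{The flow}

Let $\phi$ be the solution of $-\Delta\phi=\psi-1$ on $\bS^{k+1}$ with integral zero. For $a=(v,w)$ put
\[
\beta_a=\frac{\partial_a\phi(x_{v\cdot})}{\psi_t(x_{v\cdot})}.
\]
The one-dimensional marginals of $\psi$ are uniform, so those of $\phi$ vanish. Therefore
\begin{equation}\label{centred}
\EE[\beta_a\mid x_b,\ b\succeq a]=0.
\end{equation}

For a finite subtree $S$, define the vector field
\[
V^S=\sum_{a:\ \text{tail of }a\text{ in }S}\ \sum_{b\succeq a}\beta_a\Gamma_{ab}\,\partial_b.
\]
Each component $V^S_e$ is a test function. Let $\bar V^S$ be the smooth field on $\bS^{E(S)}$ with components $\EE[V^S_e\mid\cF_S]$.

For a smooth $f$ on this torus, put $f_v=\EE[f\mid x_{v\cdot}]$. By (\ref{drag}),
\[
\frac{d}{dt}\EE f=\sum_{v\in S}\int(\psi-1)f_v
=\sum_{v\in S}\int\nabla\phi\cdot\nabla f_v
=\sum_a\EE[\beta_a\partial_a\EE_af]=\EE[\bar V^S\cdot\nabla f].
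\]
This is the continuity equation. Thus the flow $\Phi^S_{s,t}$ of $\bar V^S$ carries the marginal of $\nu_s$ on $E(S)$ to that of $\nu_t$.

If $B\subseteq S$ is a subtree, then
\begin{equation}\label{consistent}
\EE[V^S_e\mid\cF_B]=\bar V^B_e\qquad(e\in E(B)).
\end{equation}
Indeed, suppose that $a$ contributes to $V^S_e$ and has its tail outside $B$. Then $E(B)$ lies among $a$ and its descendants, and the contribution has conditional mean zero by (\ref{centred}).

\subsection{Locality of the flow}

Fix a vertex $o$, let $B=B_R(o)$, and let $S\supseteq B$. Write $|e|$ for the distance from $o$ to the nearer end of $e$, so that $E(B)=\{e:|e|\le R\}$. Define
\[
\|\xi\|_*^2=\sum_e\exp(2\gamma|e|)\,\xi_e^2,
\]
where $\gamma>0$ is chosen below. Let $\Lambda=\Lambda(t,x)$ be the least number such that
\[
\|\nabla(\xi\cdot V^S)\|_*\le\Lambda\|\xi\|_*
\]
for all constant vectors $\xi\in\mathbb R^{E(B)}$.

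\begin{lemma}\label{norm}
There is a $\gamma>0$ such that, for every fixed $\lambda>0$, we have $\EE\exp(\lambda\Lambda)\le\exp(o(R))$, uniformly in $S$ and $t$.
\end{lemma}

\begin{proof}
For a directed edge $b$ and an edge $e$, put
\[
M^n_{be}=\sum_a\partial_e(\beta_a\Gamma_{ab}),
\]
where the sum is over $a$ with tail in $S$ and $b\in W_n(a)$. Let $N_n(u)^2$ be the sum of $(M^n_{be})^2$ over the pairs for which the shortest path containing $b$ and $e$ contains the vertex $u$. We first prove that
\begin{equation}\label{N}
\|N_n(u)\|_q\le Cq\rho^n.
\end{equation}

The function $\beta_a\Gamma_{ab}$ depends only on edges with both ends within distance $\ell$ of $[a,b]$. So it can contribute to $N_n(u)$ only if $[a,b]$ contains an edge of $E(B_\ell(u))$. Group the pairs $(a,b)$ by the first such edge $c$, and by the integer $i$ with $c\in W_i(a)$. Split each group into boundedly many classes, so that distinct edges $a$ in a class are at distance greater than $2\ell+2$. There are at most $C(n+1)$ classes, each of the form $X\times W_{n-i}(c)$. By the triangle inequality, it suffices to bound, for each class, the Euclidean norm of
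\begin{equation}\label{two}
\Big(\sum_{a\in X}\Gamma_{ab}\nabla\beta_a\Big)_b+\Big(\sum_{a\in X}\beta_a\nabla\Gamma_{ab}\Big)_b.
\end{equation}

The vectors $\nabla\beta_a$ are bounded and have disjoint supports. So the first term has norm at most $C\Sigma_n(c)^{1/2}$.

For the second term, condition on all coordinates except those behind members of $X$. The separation of $X$ ensures that every $\nabla\Gamma_{ab}$ in the sum is then determined. The $\beta_a$ are conditionally independent and bounded, and they are centred by (\ref{centred}). Khintchine's inequality in Hilbert space bounds the conditional $L^q$ norm of the second term by $C\sqrt q\,\Sigma_n(c)^{1/2}$. Lemma \ref{paths} now gives (\ref{N}).

To pass to the operator norm we use a decomposition in the style of Haagerup \cite{Haa}. Given $b,e$, let $u$ be the vertex nearest to $o$ on the shortest path containing them. Let $i$ and $j$ be the distances from $u$ to $b$ and to $e$. For fixed $(i,j)$, each of $b$ and $e$ determines $u$. The corresponding part of $M^n$ is therefore block diagonal, and the block indexed by $u$ has norm at most $N_n(u)$. Only $i,j\le n+C$ occur, and $u\in B$ when $b\in E(B)$. The weights contribute the factor $\exp(\gamma(j-i))$. Hence
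\[
\Lambda\le\max_{u\in B}N(u),\qquad N(u)=C\sum_{n\ge0}(n+1)^2\exp(\gamma n)N_n(u).
\]

Choose $\gamma$ so that $\rho\exp(\gamma)<1$, with $\rho$ as in (\ref{N}). Each $N_n(u)$ is bounded by a constant depending on $n$. So for any $\epsilon>0$, we can write $N(u)$ as a bounded variable plus one whose $L^q$ norms are at most $\epsilon q$. It follows that $\EE\exp(\lambda N(u))\le C_\lambda$ for every $\lambda$. For each $j\ge1$, Jensen's inequality gives
\[
\EE\exp(\lambda\Lambda)\le(|B|\,C_{j\lambda})^{1/j}.
\]
Since $j$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{local}
Fix $q\ge2$ and a smooth function $f$ of $x_{o\cdot}$. If $x$ has law $\nu_0$, then
\[
\big\|f(\Phi^S_{0,1}x)-f(\Phi^B_{0,1}x)\big\|_q\le\exp(-\gamma R+o(R)),
\]
uniformly in $S\supseteq B$.
\end{lemma}

\begin{proof}
Given $\cF_B$, the branches outside $E(B)$ are independent. By Lemma \ref{lsi} and tensorisation, their joint law satisfies a uniform logarithmic Sobolev inequality. Such an inequality implies $\|F-\EE F\|_q\le C_q\|\,|\nabla F|\,\|_q$; see \cite{AS}. Apply this conditionally to $F=\xi\cdot V^S$. By (\ref{consistent}),
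\begin{equation}\label{poinc}
\EE\big[|\xi\cdot(V^S-\bar V^B)|^q\mid\cF_B\big]^{1/q}
\le C_q\exp(-\gamma R)\,\EE[\Lambda^q\mid\cF_B]^{1/q}\,\|\xi\|_*.
\end{equation}

Next we bound the derivative of $\bar V^B$. By (\ref{score}), with the edges $|e|=R$ directed outwards,
\[
\partial_e(\xi\cdot\bar V^B)=\EE[\partial_eF\mid\cF_B]+\mathbf 1\{|e|=R\}\,\EE[s_eF\mid\cF_B].
\]
These $s_e$ are conditionally independent, bounded and centred. Bessel's inequality and the case $q=2$ of (\ref{poinc}) give
\begin{equation}\label{barV}
\|\nabla(\xi\cdot\bar V^B)\|_*\le C\bar\Lambda\|\xi\|_*,\qquad \bar\Lambda=\EE[\Lambda^2\mid\cF_B]^{1/2}.
\end{equation}
The function $y\mapsto\cosh\sqrt y$ is convex, so Lemma \ref{norm} holds for $\bar\Lambda$ as well.

Put $f_t=f\circ\Phi^B_{t,1}$, so that $\partial_tf_t+\bar V^B\cdot\nabla f_t=0$. Differentiate this equation in $x$, and apply (\ref{barV}) and Gronwall's inequality along the flow:
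\[
\|\nabla f_t(x)\|_*\le C_f\exp\Big(C\int_t^1\bar\Lambda(s,\Phi^B_{t,s}x)\,ds\Big).
\]
If $x$ has law $\nu_t$, then $\Phi^B_{t,s}x$ has the law given by $\nu_s$. By Jensen's inequality, every fixed moment of $\|\nabla f_t\|_*$ under $\nu_t$ is at most $\exp(o(R))$.

Finally, differentiating $f_t(\Phi^S_{0,t}x)$ in $t$ gives
\[
f(\Phi^S_{0,1}x)-f(\Phi^B_{0,1}x)=\int_0^1\big[\nabla f_t\cdot(\bar V^S-\bar V^B)\big](\Phi^S_{0,t}x)\,dt.
\]
The integrand is evaluated at a sample of $\nu_t$. Replacing $\bar V^S$ by $V^S$ can only increase its $L^q(\nu_t)$ norm. Since $\nabla f_t$ is $\cF_B$-measurable, we may take $\xi=\nabla f_t$ in (\ref{poinc}). Cauchy--Schwarz and the moment bounds above complete the proof.
\end{proof}

\noindent\textit{Proof of Proposition \ref{sim}:}
Order $\Omega$, and let $F_i(x_{v\cdot})$ be the conditional probability that $\sigma_v\le i$ under (\ref{joint}). Starting from the labels $(x,\omega)$, define for $v\in S$
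\[
F^S_{v,i}=F_i\big((\Phi^S_{0,1}x)_{v\cdot}\big),\qquad \sigma^S_v=\min\{i:\omega_v\le F^S_{v,i}\}.
\]
Then $\sigma=\sigma^S$ is a $Q$-walk on $S$. Put $\sigma'_v=\sigma_v^{B_R(v)}$. All our constructions are equivariant, so this is a local rule of radius $R+1$.

Let $\delta'=\delta/(2|\Omega|)$, and let $D$ be the set of $v\in S$ for which $|\omega_v-F^S_{v,i}|\le\delta'$ for some $i$. Given $x$, the vertices belong to $D$ independently, each with probability at most $\delta$.

If $v\notin D$ and $\sigma'_v\ne\sigma_v$, then $|F^S_{v,i}-F^{B_R(v)}_{v,i}|>\delta'$ for some $i$. By Lemma \ref{local} and Markov's inequality, this has probability at most $\exp(-q\gamma R+o(R))$ for each fixed $q$. Take $q>K/\gamma$.
\hfill$\square$

\section{Repairing the errors}\label{repair}

We return to a matrix $P$ satisfying (A) and (B). Since $\theta(P_\delta)=(1-\delta)\theta$, condition (A) and the Kesten--Stigum bound give $k\theta^2\le1$. Hence Proposition \ref{sim} applies to $Q=P_\delta$ for every $\delta\in(0,1)$. Also $P$ is aperiodic, so we can fix $m\ge1$ such that $P^m$ is strictly positive.

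Given a configuration $\sigma$, call an edge \textit{violated} if its two values are not adjacent in $H$. For a directed edge $(u,v)$, consider the $k$-ary tree of depth $r$ rooted at $v$ and leading away from $u$. Call $(u,v)$ \textit{$r$-rigid} if this tree contains no violated edge and its root is not $r$-free.

An $r$-rigid edge $a$, with $r\ge m$, has at least two $(r-m)$-rigid edges in $W_m(a)$. To see this, suppose that every vertex of generation $m$, except possibly $w$, is $(r-m)$-free. Join any desired root value to $\sigma_w$ by a walk of length $m$ in $H$, and extend it to a homomorphism on generations $0,\dots,m$. Keep $\sigma$ below $w$, and use freeness below the other vertices. This shows that the root is $r$-free.

It follows that $z_r\le k^{2m}z_{r-m}^2$. By (B), $z_r$ decays doubly exponentially. In particular,
\begin{equation}\label{zr}
z_{r-2m}\le e^{-r^4}\qquad\text{for all large }r.
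\end{equation}

We choose $r$ large, then $\delta$ small in terms of $r$, then $R$ large in terms of both. Let $\sigma'$ be given by Proposition \ref{sim} with $Q=P_\delta$, the same $\delta$, and $K=4r^2$.

Call a vertex $v$ \textit{bad} for a configuration if $B_r(v)$ contains a violated edge or $v$ is the head of an $r$-rigid edge. Put $\epsilon=1/(4r+4)$. Call a connected vertex set \textit{dense} if at least a fraction $\epsilon$ of its vertices are bad for $\sigma'$.

\begin{lemma}\label{dense}
For $1\le s\le3R$, a given vertex $o$ of $T$ lies in a dense set of size $s$ with probability at most $2e^{-r^2s}$.
\end{lemma}

\begin{proof}
Use Proposition \ref{sim} with $S=B_{5R}(o)$. Outside an event of probability at most $|S|e^{-KR}\le e^{-3r^2R}$, we have $\sigma'=\sigma$ on $B_{4R}(o)\setminus D$. Suppose that this holds.

There are at most $(e(k+1))^s$ connected sets $X$ of size $s$ containing $o$. If such an $X$ is dense, then one of the following holds for at least $\epsilon s/2$ of its vertices $v$:
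\begin{itemize}
\item[(a)] $B_r(v)$ contains a point of $D$ or an edge violated by $\sigma$;
\item[(b)] $v$ is the head of an edge that is $r$-rigid for $\sigma$.
\end{itemize}
We bound the probability of each case for a fixed $X$.

In case (a), the $r$-neighbourhood of $X$ has at most $C_rs$ vertices and edges. It contains at least $s/C_r$ points of $D$ or at least $s/C_r$ violated edges. Only a restart edge can be violated, so $j$ given edges are all violated with probability at most $\delta^j$. Thus case (a) has probability at most
\[
2\cdot2^{C_rs}\delta^{s/C_r}.
\]

In case (b), choose $N\ge\epsilon s/C$ of the vertices $v$ at pairwise distance greater than $4m$. Here and in the rest of this proof, $C$ depends only on $k$ and $m$. Each chosen $v$ has four $(r-2m)$-rigid edges whose heads are at distance $2m$ from $v$ and whose subtrees are disjoint. At most one of these subtrees contains $o$. Select two that do not; their edges point away from $o$.

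Consider the tree spanned by $o$ and all the selected heads, rooted at $o$. The two heads selected for $v$ produce a branching vertex in $B_{2m}(v)$. These $N$ branching vertices are distinct, so the tree has at least $N$ leaves other than $o$. We have therefore found at least $N$ edges that are $(r-2m)$-rigid, point away from $o$, have disjoint subtrees, and lie within distance $2m$ of $X$.

There are at most $2^{Cs}$ choices for this set of edges. Given the values at their heads, the subtrees are independent. Each edge is then rigid with probability at most $z_{r-2m}+\delta k^r$, where the second term allows for a restart. So case (b) has probability at most
\[
2^{Cs}\big(z_{r-2m}+\delta k^r\big)^{\epsilon s/C}.
\]
By (\ref{zr}), for large $r$ and then small $\delta$, the sum of both bounds over all $X$ is at most $e^{-r^2s}$.
\end{proof}

\subsection{General case}

We prove Theorem \ref{general} with $g=13R$. Attach infinite trees to $G$ to obtain a $(k+1)$-regular graph $G^+$. This changes neither the girth nor the distances in $G$. Run the local rule on $G^+$. The events in Lemma \ref{dense} depend only on the labels in $B_{5R}(o)$, which is a tree, so the lemma holds in $G^+$.

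For $o\in G$, let $\mathcal E_o$ be the event that $o$ lies in a dense set of size between $R$ and $3R$. It has probability at most $3e^{-r^2R}$. An event determined by a ball of radius $5R$ shares labels with at most $M=(k+1)^{11R}$ of the events $\mathcal E_o$.

Put $y=e^{-r^2R/2}$. For large $r$ we have $My\to0$ as $R\to\infty$, and so $\PP(\mathcal E_o)\le y(1-y)^M$ for large $R$. By the Lov\'asz local lemma, the event $\mathcal G$ that no $\mathcal E_o$ occurs has positive probability. The conditional form of the lemma \cite{HSS} also gives
\begin{equation}\label{LLL}
\PP(\mathcal E\mid\mathcal G)\le(1-y)^{-M}\PP(\mathcal E)=(1+o(1))\PP(\mathcal E)
\end{equation}
for every event $\mathcal E$ determined by a ball of radius $5R$. Condition on $\mathcal G$.

We group the errors by a merging argument familiar from bootstrap percolation \cite{AL}. The \textit{seeds} are the bad vertices of $G$ and the vertices of $Z$. Initially each seed is a cluster. Whenever two clusters are at distance at most $2r+2$, replace them by their union together with a shortest path between them. By induction, a cluster $X$ formed from $j$ seeds satisfies
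\[
|X|+2r+1\le(2r+2)j.
\]

Suppose that some cluster reaches size $R$. The first to do so has size at most $3R$, and so contains at most one vertex of $Z$. It has at least $|X|/(2r+2)-1\ge\epsilon|X|$ bad vertices, which contradicts $\mathcal G$. Thus the final clusters have fewer than $R$ vertices each. Their $(r+1)$-neighbourhoods are disjoint, and by the girth assumption each induces a tree.

On each cluster $X$, choose any homomorphism to $H$ that takes the prescribed value at its vertex of $Z$, if it has one. Now consider an edge $uv$ of $G$ with $u\in X$ and $v\notin X$. The vertex $v$ lies in no cluster, so it is not bad. It is therefore $r$-free in the tree leading away from $u$. Give $v$ a value adjacent to the new value at $u$, and extend to a homomorphism on that tree which agrees with $\sigma'$ in generation $r$. Elsewhere keep $\sigma'$.

By construction, no edge of $G$ with an end within distance $r$ of a cluster is violated. Every other edge keeps its values and has no bad end, so it is not violated either. This proves (i).

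For (ii), take $Z=\emptyset$, so that every cluster is dense. The repair changes $B_h(v)$ only if a dense set of size less than $R$ meets $B_{h+r}(v)$. By Lemma \ref{dense} and (\ref{LLL}), this has conditional probability at most $4(k+1)^{h+r+1}e^{-r^2}$.

By (\ref{LLL}) again, conditioning on $\mathcal G$ changes the law of $\sigma'$ on $B_h(v)$ by $o(1)$ in total variation. By Proposition \ref{sim} and the restart description of $P_\delta$, the unconditioned law is within $|B_h(v)|(2\delta+e^{-KR})$ of the $P$-walk. Choosing $r$, $\delta$ and $R$ in that order makes the three errors sum to less than $\eta$. This completes the proof of Theorem \ref{general}.

\subsection{Colouring case}

Take $k=4$, and let $P$ be simple random walk on the triangle. Then $P_\delta$ is the three-state symmetric channel with $\lambda=-(1-\delta)/2$. Since $4\lambda^2<1$, condition (A) holds by \cite{OAI3}.

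For (B) we use the usual freezing recursion (see \cite{Sem}). Let $y_r$ be the probability that generation $r$ determines the colour of the root. A colour is excluded at the root exactly when some child is forced to have that colour. Inclusion--exclusion over the two other colours gives
\[
y_{r+1}=1-2(1-y_r/2)^4+(1-y_r)^4=y_r\Big(1-(1-y_r)^3-\frac{y_r^3}{8}\Big).
\]
The last factor is less than $1$ throughout $[0,1]$, so $y_r\to0$. Hence $z_{r+1}\le4y_r\to0$. Theorem \ref{general} now gives the first statement of Theorem \ref{five}.

Keep the same $g$, and let $G$ be a random $5$-regular graph. With high probability, no subgraph on at most $3g$ vertices has more edges than vertices. In that case the cycles of length less than $g$ are vertex-disjoint. Delete their edges, and let $Z$ be the set of their vertices. The remaining graph has girth at least $g$. The vertices of $Z$ are at pairwise distance at least $g$ in it, since a shorter path, together with the one or two deleted cycles at its ends, would form a forbidden subgraph.

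Colour each deleted cycle properly with three colours. By Theorem \ref{general}(i), this extends to a proper $3$-colouring of $G$. With high probability $G$ contains an odd cycle, so its chromatic number is exactly $3$. This proves Theorem \ref{five}.

Finally, Sly \cite{Sly} proved that reconstruction is impossible for $q$-colourings of the $k$-ary tree when
\[
k\le q\big(\ln q+\ln\ln q+1-\ln2-o(1)\big).
\]
For $q=\lfloor\Delta/(\ln\Delta+b)\rfloor$ we have $\ln q+\ln\ln q=\ln\Delta+o(1)$. Since $b<1-\ln2$, Sly's condition holds with $k=\Delta-1$ for all large $\Delta$. Theorem \ref{general} gives Corollary \ref{large}.

\begin{thebibliography}{99}
\small
\bibitem{AS} S. Aida and D. Stroock. Moment estimates derived from Poincar\'e and logarithmic Sobolev inequalities. \textit{Math. Res. Lett.} 1, 1994.
\bibitem{AL} M. Aizenman and J. Lebowitz. Metastability effects in bootstrap percolation. \textit{J. Phys. A} 21, 1988.
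\bibitem{BL} D. Bakry and M. Ledoux. L\'evy--Gromov's isoperimetric inequality for an infinite dimensional diffusion generator. \textit{Invent. Math.} 123, 1996.
\bibitem{BST} N. Bhatnagar, A. Sly and P. Tetali. Reconstruction threshold for the hardcore model. arXiv:1004.3531.
\bibitem{Bir} G. Birkhoff. Extensions of Jentzsch's theorem. \textit{Trans. Amer. Math. Soc.} 85, 1957.
\bibitem{BCMR} C. Borgs, J. Chayes, E. Mossel and S. Roch. The Kesten--Stigum reconstruction bound is tight for roughly symmetric binary channels. \textit{FOCS}, 2006.
\bibitem{BW} G. Brightwell and P. Winkler. Graph homomorphisms and phase transitions. \textit{J. Combin. Theory Ser. B} 77, 1999.
\bibitem{Diaz} J. D\'iaz, A. Kaporis, G. Kemkes, L. Kirousis, X. P\'erez and N. Wormald. On the chromatic number of a random 5-regular graph. \textit{J. Graph Theory} 61, 2009.
\bibitem{Gr} B. Gr\"unbaum. A problem in graph coloring. \textit{Amer. Math. Monthly} 77, 1970.
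\bibitem{Haa} U. Haagerup. An example of a non nuclear $C^*$-algebra, which has the metric approximation property. \textit{Invent. Math.} 50, 1979.
\bibitem{HSS} B. Haeupler, B. Saha and A. Srinivasan. New constructive aspects of the Lov\'asz local lemma. \textit{J. ACM} 58, 2011.
\bibitem{JM} S. Janson and E. Mossel. Robust reconstruction on trees is determined by the second eigenvalue. \textit{Ann. Probab.} 32, 2004.
\bibitem{JT} T. Jensen and B. Toft. \textit{Graph Coloring Problems}. Wiley, 1995.
\bibitem{KS} H. Kesten and B. Stigum. Additional limit theorems for indecomposable multidimensional Galton--Watson processes. \textit{Ann. Math. Statist.} 37, 1966.
\bibitem{Kim} J. H. Kim. On Brooks' theorem for sparse graphs. \textit{Combin. Probab. Comput.} 4, 1995.
\bibitem{KPW} F. Krzakala, A. Pagnani and M. Weigt. Threshold values, stability analysis, and high-$q$ asymptotics for the coloring problem on random graphs. \textit{Phys. Rev. E} 70, 2004.
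\bibitem{Martin} J. B. Martin. Reconstruction thresholds on regular trees. arXiv:math/0305400.
\bibitem{MSW} F. Martinelli, A. Sinclair and D. Weitz. Glauber dynamics on trees: boundary conditions and mixing time. \textit{Comm. Math. Phys.} 250, 2004.
\bibitem{Moser} J. Moser. On the volume elements on a manifold. \textit{Trans. Amer. Math. Soc.} 120, 1965.
\bibitem{NSZ} D. Nam, A. Sly and L. Zhang. Ising model on trees and factors of IID. arXiv:2012.09484.
\bibitem{OAI3} OpenAI. The exact reconstruction threshold for the three-state symmetric channel. Preprint, September 2026, github.com/openai/math.
\bibitem{OAII} OpenAI. The sharp factor-of-IID threshold for the free Ising model on regular trees. Preprint, September 2026, github.com/openai/math.
\bibitem{Sem} G. Semerjian. On the freezing of variables in random constraint satisfaction problems. \textit{J. Stat. Phys.} 130, 2008.
\bibitem{SW} L. Shi and N. Wormald. Colouring random 4-regular graphs; Colouring random regular graphs. \textit{Combin. Probab. Comput.} 16, 2007.
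\bibitem{Sly} A. Sly. Reconstruction of random colourings. \textit{Comm. Math. Phys.} 288, 2009.
\bibitem{Tho} R. Thornton. Factor of iid colorings of trees. arXiv:2402.02575.
\end{thebibliography}

\end{document}
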